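# Blackbox identity testing for depth-3 circuits over finite fields: the top fanin leaves the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $C$ be a depth-3 circuit with $n$ variables, degree $d$ and top fanin $k$. The deterministic identity tests of Kayal & Saxena (non-blackbox, 2006) and of Saxena & Seshadhri (blackbox, 2011) run in time $\mathrm{poly}(nd^k)$. To our knowledge, no test with an exponent independent of $k$ was known over any field.

We give such a test over every finite field $\mathbb{F}_q$. It is blackbox and runs in time $f(k,q)\cdot\mathrm{poly}(nd)$, for a computable function $f$ and a fixed polynomial. Thus, over each fixed finite field, depth-3 identity testing is fixed-parameter tractable in the top fanin.

The main tool is a blackbox reduction from $n$ variables to *two*, whatever the value of $k$. It removes the linear polynomials of the circuit one direction at a time, using determinants of shifts. Our function $f$ is not elementary, and the result does not extend to arbitrary coefficients from an infinite field.

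# 1 Introduction

Polynomial identity testing (PIT) asks whether an arithmetic circuit computes the zero polynomial. A *blackbox* test may only evaluate the circuit, at points with coordinates in the base field or in an extension of it. A random point works with high probability, and the challenge is to choose the points deterministically.

A $\Sigma\Pi\Sigma(k,d,n)$ circuit is an expression $C=T_1+\cdots+T_k$, where each $T_i$ is a product of at most $d$ linear polynomials in $x_1,\ldots,x_n$. The number $k$ is the *top fanin*. Kayal & Saxena [KS07] gave a non-blackbox test for these circuits that runs in time $\mathrm{poly}(nd^k)$. Saxena & Seshadhri [SS12] matched this time with a blackbox test over every field. They reduce the circuit to $k$ variables and then search a grid of $(d+1)^k$ points. They ended by asking whether the structure of $k$-variate identities of fanin $k$ can be used to do better.

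We show that over finite fields it can.

**Theorem 1** *There are a computable function $f$ and an absolute constant $c$ such that the following holds. A deterministic blackbox algorithm tests $\Sigma\Pi\Sigma(k,d,n)$ circuits over $\mathbb{F}_q$ for zeroness in time $f(k,q)\cdot(nd)^c$.*

Table 1 compares this with earlier blackbox tests. The running times, counted in bit operations, are polynomial in the entries.

Table 1: Depth-3 blackbox PIT over a fixed finite field

| Paper | Time complexity |
|---|---|
| [KS11] | $nd^{\,2^{k^2}\log^{k-2}d}$ |
| [SS13] | $nd^{\,k^2\log d}$ |
| [SS12] | $nd^k$ |
| This paper | $f(k)\cdot nd$ |

As far as we know, Theorem 1 is new even for $\mathbb{F}_2$ and even for non-blackbox algorithms. It also shows that a constant top fanin is not the limit of polynomial time. For each $q$ there is an unbounded, though very slowly growing, function $k(\cdot)$ such that $\Sigma\Pi\Sigma(k(nd),d,n)$ circuits over $\mathbb{F}_q$ have a polynomial time blackbox test.

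The theorem falls short of a full solution of depth-3 PIT in two ways. First, $f$ is a tower of exponentials of height $O(q^k)$, so we improve on $d^k$ only when $d$ is large in terms of $k$ and $q$. Second, the proof needs the coefficients of the variables to come from a small field. For general circuits over $\mathbb{Q}$, for instance, it gives no improvement.

## 1.1 Variable reduction

The earlier blackbox tests restrict the circuit to a subspace on which a certain set of linear forms keeps its rank. The dimension of that subspace grows with $k$, and it ends up in the exponent. We use such a restriction only as a first step. A second step, which does not preserve rank, brings the dimension down to two.

Our results hold for a somewhat larger class of circuits. A circuit over an extension field of $\mathbb{F}_q$ has *$\mathbb{F}_q$-slopes* if, in each of its linear polynomials, the coefficients of the variables lie in $\mathbb{F}_q$. The constant terms are arbitrary, and so are scalar factors of the $T_i$. Every circuit over $\mathbb{F}_q$ has $\mathbb{F}_q$-slopes.

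**Theorem 2** *There are computable functions $f_0$ and $\Lambda$ of $(k,q)$, and a deterministic algorithm, with the following property. On input $(k,d,n,q)$ the algorithm outputs a finite field $\mathbb{K}\supseteq\mathbb{F}_q$ and at most*

$$f_0\cdot n^2\cdot(\log_2 2d)^{\Lambda}$$

*substitutions $\Psi_i$. Each replaces $x_1,\ldots,x_n$ by linear polynomials over $\mathbb{K}$ in two variables $z,t$. A $\Sigma\Pi\Sigma(k,d,n)$ circuit $C$ with $\mathbb{F}_q$-slopes is zero iff $\Psi_i(C)=0$ for all $i$. The algorithm runs in time $f(k,q)\cdot\mathrm{poly}(nd)$ for a computable $f$.*

**Remark:** The field $\mathbb{K}$ has degree $O(n+k+\log(\Lambda d))$ over $\mathbb{F}_q$, so its elements have short descriptions.

A bivariate polynomial of degree $d$ can be tested on a grid of $(d+1)^2$ points. This gives the following hitting set, and with it Theorem 1.

**Theorem 3** *There is a computable function $f$ such that the following holds. Given $(k,d,n,q)$, one can construct in deterministic time $f(k,q)\cdot\mathrm{poly}(nd)$ a set $\mathcal{H}\subseteq\mathbb{K}^n$ of size at most $f(k,q)\cdot n^2d^3$. Every nonzero $\Sigma\Pi\Sigma(k,d,n)$ circuit with $\mathbb{F}_q$-slopes is nonzero at some point of $\mathcal{H}$.*

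The exponent $3$ can be replaced by $2+\varepsilon$ for any fixed $\varepsilon>0$.

## 1.2 History

Dvir & Shpilka [DS07] began the study of bounded top fanin by bounding the rank of depth-3 identities. Karnin & Shpilka [KS11] turned rank bounds into blackbox tests. Kayal & Saraf [KS09] proved a constant rank bound over the reals, and Saxena & Seshadhri [SS13] improved the bounds over all fields. Over finite fields the rank of an identity can grow with $\log d$ [KS07]. The test of [SS12] avoids this obstacle by preserving only a small certificate of nonzeroness. It is the closest predecessor of our work, and we use the same certificate.

Much of the later work enlarges the circuit class. Agrawal, Saha, Saptharishi & Saxena [ASSS16] treat product gates of bounded transcendence degree. Bounded depth-4 circuits are treated in [PS21, DDS21, GOS25, GOSSS26]. The exponents of these tests still depend on the bounded parameter. For unbounded top fanin, subexponential time tests are known in zero or large characteristic [LST21, AF22]. Stronger results are known for special product gates. Sums of powers of linear forms have polynomial size hitting sets [BLM+26], and Waring and tensor decompositions have fixed-parameter reconstruction algorithms [PSV24]. See [KST26] for a recent account.

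Several of our ingredients have a history of their own. Removing a function of a linear form by shifting along the kernel of that form is a classical device. It appears in the finite difference proof of the Darmois–Skitovich theorem [KLR73] and in the Cauchy–Schwarz arguments of Green & Tao [GT10]. The determinant of shifts is the Casoratian, the discrete analogue of the Wronskian. Wronskians were applied to sums of products by Koiran, Portier & Tavenas [KPT15], and a related divide-and-differentiate induction appears in [DDS21]. Hitting sets formed from a base point and its sparse perturbations appear in [SV15, ASS13].

What is new here is the elimination theorem (Theorem 10), whose bound on the number of steps is independent of the degree in every characteristic, together with its use on the output of the $k$-variate reduction.

## 1.3 Organization

Section 2 gives definitions and an outline of the argument. Section 3 collects the tools from earlier work. Section 4 proves the elimination theorem and then Theorems 2 and 3. The appendices prove the two results that we quote about ideals.

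# 2 Preliminaries and Intuition

We write $[n]$ for $\{1,\ldots,n\}$. We let $\mathbb{F}$ be an algebraically closed field containing $\mathbb{F}_q$ and all coefficients of the circuit under discussion. Finite extensions of $\mathbb{F}_q$ are regarded as subfields of $\mathbb{F}$. We assume $k\ge2$ and $d\ge1$. For vectors $a,y$ we write $a\cdot y=\sum_ia_iy_i$, and $a^\perp$ denotes the hyperplane $a\cdot y=0$.

A *linear form* is a homogeneous linear polynomial. A *multiplication term* is a nonzero scalar times a product of nonzero linear forms. If an ideal $I$ is given by a list of multiplication terms, its *radical span* $\mathrm{radsp}(I)$ is the span of their linear factors. The zero ideal is given by the empty list.

**Definition 4** *Let $\mathbb{E}$ be any field, and let $y=(y_1,\ldots,y_\kappa)$ be variables.*

[**Ridge circuits**] *Let $a_1,\ldots,a_m\in\mathbb{E}^\kappa$ be nonzero vectors. A* ridge term *with directions $a_1,\ldots,a_m$ is a polynomial $c\cdot\prod_{j\in[m]}P_j(a_j\cdot y)$, where $c\in\mathbb{E}$ and the $P_j$ are univariate polynomials over $\mathbb{E}$. A $(k,d)$-*ridge circuit *is a sum of at most $k$ ridge terms, each of degree at most $d$.*

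[**Short sums**] *For $B\subseteq\mathbb{E}^\kappa$, let $B^{(s)}$ be the set of sums of at most $s$ elements of $B$. Repetitions are allowed, and the empty sum is $0$.*

[**Rich sets**] *A set $B\subseteq a^\perp$ is $D$-*rich for $a$ *if there are a basis $h_1,\ldots,h_{\kappa-1}$ of $a^\perp$ and a set $E\subseteq\mathbb{E}$ with $|E|>D$ such that every vector $\sum_i\epsilon_ih_i$ with all $\epsilon_i\in E$ is a sum of elements of $B$. These sums may have any length.*

[**The function** $\Lambda$] *Let $\Lambda(k,0):=1$ and $\Lambda(k,m):=k\cdot\Lambda(k!,m-1)$.*

Ridge terms with given directions are closed under products. They are also closed under shifts $y\mapsto y+g$, since $P(a\cdot(y+g))$ is again a polynomial in $a\cdot y$. Since $k!\le2^{2^k}$, the number $\Lambda(k,m)$ is at most a tower of $O(m)$ twos topped by $k$.

## 2.1 Intuition and main ideas

The reduction of [SS12] leaves a circuit in about $k$ variables. We arrange that $k-1$ of these variables, called $y$, still have their coefficients in $\mathbb{F}_q$. There is one further variable $z$, which we treat as a scalar. Each linear polynomial now has the shape $a\cdot y+c$ with $a\in\mathbb{F}_q^{k-1}$. There may be $kd$ different polynomials, but they point in fewer than $q^{k-1}$ directions. So we have a ridge circuit whose number of directions does not depend on $d$.

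Next we restrict $y$ to a line that is parallel to none of the hyperplanes $a^\perp$. The circuit may well vanish on this line. We claim that it cannot also vanish on all translates of the line by short sums of certain fixed vectors.

To see why, fix a direction $a$ and write the circuit as $\sum_j c_j(a\cdot y)\,U_j(y)$, where the $U_j$ use only the other directions. Shifts inside $a^\perp$ do not change the coefficients $c_j$. So the values of the circuit at several such shifts form a matrix–vector product. The vector consists of the $c_j$. It stays nonzero on every translate of the line, because $a\cdot y$ is nonconstant there. The determinant of the matrix is a ridge circuit with up to $k!$ terms and one direction fewer, and we handle it by induction. The number of terms grows very fast, but it never depends on $d$.

One difficulty is special to characteristic $p$. A bounded set of shifts generates a bounded group, and a polynomial of degree $d$ can be periodic under that group. We therefore take $O(\log d)$ generators, so that the group is too large for this to happen. We never search the whole group. A dimension argument shows that sums of boundedly many generators suffice, and there are only polylogarithmically many of those.

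# 3 Necessary tools

This section supplies the first reduction. We recall the certificate of nonzeroness, and then give rank-preserving matrices whose entries lie in $\mathbb{F}_q$ itself.

## 3.1 Low rank certificates

The next two statements are from [SS13], and they appear as Theorem 6 and Lemma 10 in [SS12]. We state the first in the simplified form that we need. Proofs are in Appendices A and B.

**Theorem 5 (Certificate for a non-identity)** *Let $C\ne0$ be a sum of at most $k$ multiplication terms of degree $d$ over $\mathbb{F}$. There are an ideal $I$ generated by multiplication terms, a term $T$ of $C$, and a scalar $\alpha\ne0$ such that*

$$C\equiv\alpha T\not\equiv0\pmod I.$$

*Moreover, $\mathrm{radsp}(I)$ is spanned by at most $k-1$ linear factors of the terms of $C$.*

**Lemma 6 (Cancellation)** *Let $I$ be generated by multiplication terms, and let $\ell\notin\mathrm{radsp}(I)$ be a linear form. If $\ell G\in I$, then $G\in I$.*

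The following is the argument of [SS12, Lemma 11], stated for an arbitrary linear map.

**Lemma 7** *Let $C$ and $I$ be as in Theorem 5, and put $N:=\mathrm{radsp}(I)$. Let $\Psi$ be a homomorphism of polynomial rings over $\mathbb{F}$ that sends variables to linear forms. Suppose that $\Psi$ is injective on $N+\mathbb{F}\ell$ for every linear factor $\ell$ of a term of $C$. Then $\Psi(C)\ne0$.*

**Proof.** Write $T=GH$, where $G$ is the product of the factors of $T$ that lie in $N$. Since $T\notin I$, we have $G\notin I$. Let $I'$ be generated by the images of the generators of $I$. These images are multiplication terms, and $\mathrm{radsp}(I')=\Psi(N)$.

Suppose $\Psi(C)=0$. Then $\Psi(G)\Psi(H)\in I'$. By the injectivity assumption, every linear factor of $\Psi(H)$ lies outside $\Psi(N)$. So Lemma 6 gives $\Psi(G)\in I'$.

Since $\Psi$ is injective on $N$, there is a linear homomorphism $\Phi$ in the opposite direction such that $\Phi\circ\Psi$ fixes $N$ pointwise. Then $\Phi\circ\Psi$ fixes $G$ and the generators of $I$. Applying $\Phi$ to $\Psi(G)\in I'$ gives $G\in I$, a contradiction. ∎

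## 3.2 A linear transformation over $\mathbb{F}_q$

The Vandermonde matrices of [SS12] have their entries in a large field, so they would create too many directions. We use instead the powering construction of small-bias spaces, due to Alon, Goldreich, Håstad & Peralta [AGHP92].

**Lemma 8** *Given $n,\kappa\ge1$, one can construct in time $\mathrm{poly}(n,q^{\kappa^2})$ a family $\mathcal{W}$ of at most $n^2\kappa^2q^{2\kappa^2+2}$ matrices in $\mathbb{F}_q^{n\times\kappa}$ with the following property. For every subspace $V\subseteq\mathbb{F}_q^n$ of dimension at most $\kappa$, there is $W\in\mathcal{W}$ such that $v\mapsto W^{\mathsf T}v$ is injective on $V$.*

**Proof.** Let $\mathbb{L}$ be the smallest extension of $\mathbb{F}_q$ with more than $n\kappa q^{\kappa^2}$ elements, and let $\mathrm{Tr}:\mathbb{L}\to\mathbb{F}_q$ be the trace. For $\beta,\gamma\in\mathbb{L}$ define

$$(W_{\beta,\gamma})_{ij}:=\mathrm{Tr}\big(\gamma\,\beta^{(i-1)\kappa+j}\big).$$

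These matrices form $\mathcal{W}$. There are at most $|\mathbb{L}|^2\le n^2\kappa^2q^{2\kappa^2+2}$ of them.

Assume $V\ne0$, and let the rows of $A\in\mathbb{F}_q^{r\times n}$ be a basis of $V$. For a nonzero $M\in\mathbb{F}_q^{r\times\kappa}$, the entrywise inner product of $M$ with $AW_{\beta,\gamma}$ equals $\mathrm{Tr}(\gamma P_M(\beta))$, where

$$P_M(X):=\sum_{i,j}(A^{\mathsf T}M)_{ij}\,X^{(i-1)\kappa+j}.$$

Since $A^{\mathsf T}$ is injective, $P_M$ is nonzero, and its degree is at most $n\kappa$. There are fewer than $q^{\kappa^2}$ choices of $M$. So some $\beta\in\mathbb{L}$ is a root of no $P_M$.

Fix this $\beta$. Because the trace form is nondegenerate, no nonzero $M$ is orthogonal to the image of the $\mathbb{F}_q$-linear map $\gamma\mapsto AW_{\beta,\gamma}$. Hence this map is onto $\mathbb{F}_q^{r\times\kappa}$. In particular, $AW_{\beta,\gamma}$ has rank $r$ for some $\gamma$. ∎

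# 4 Analysis

We first show that short sums of shifts detect linear independence. We then use this to eliminate the directions of a ridge circuit one by one. These two steps work over any field $\mathbb{E}$. The size of $\mathbb{F}_q$ enters only in Section 4.3, where we count directions.

## 4.1 Short sums detect independence

**Lemma 9 (A nonzero Casoratian)** *Let $a\in\mathbb{E}^\kappa$ be nonzero, and put $u:=a\cdot y$. Let $U_1,\ldots,U_r\in\mathbb{E}[y]$ have degree at most $D$ and be linearly independent over the field $\mathbb{E}(u)$. Let $B\subseteq a^\perp$ be $D$-rich for $a$. Then there are $g_1,\ldots,g_r\in B^{(r-1)}$ such that*

$$\det\big(U_j(y+g_i)\big)_{i,j\in[r]}\ne0.$$

**Proof.** Write $U=(U_1,\ldots,U_r)$. Let $V_s\subseteq\mathbb{E}(y)^r$ be the $\mathbb{E}(y)$-span of the vectors $U(y+g)$ with $g\in B^{(s)}$. We have $\dim V_0=1$ and $V_s\subseteq V_{s+1}$. We show that this inclusion is strict unless $V_s$ is the whole space. It then follows that $\dim V_{r-1}=r$, which is the lemma.

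Suppose that $V_s=V_{s+1}$ is a proper subspace. For $b\in B$, the shift $y\mapsto y+b$ is an automorphism of the field $\mathbb{E}(y)$. Applied coordinatewise, it maps $V_s$ into $V_{s+1}=V_s$. Hence $V_s$ contains $U(y+g)$ for every sum $g$ of elements of $B$, of any length.

Choose a nonzero $c\in\mathbb{E}(y)^r$ orthogonal to $V_s$. Take $h_1,\ldots,h_{\kappa-1}$ and $E$ from the definition of a rich set, and consider

$$G(\epsilon):=\sum_{j\in[r]}c_j(y)\,U_j\Big(y+\sum_i\epsilon_ih_i\Big).$$

This is a polynomial in $\epsilon$ over $\mathbb{E}(y)$, of degree at most $D$. It vanishes on $E^{\kappa-1}$, and $|E|>D$. So $G=0$.

Now choose $h_0$ with $a\cdot h_0=1$, and change coordinates by $y=uh_0+\sum_iy'_ih_i$. Expand $U_j=\sum_\mu U_{j,\mu}(u)\,(y')^\mu$ in monomials in $y'$. The identity $G=0$ reads

$$\sum_\mu\Big(\sum_jc_j(y)\,U_{j,\mu}(u)\Big)(y'+\epsilon)^\mu=0.$$

The polynomials $(y'+\epsilon)^\mu$ are linearly independent over $\mathbb{E}(y)$, so every inner sum vanishes. Thus the rows of the matrix $(U_{j,\mu}(u))_{j,\mu}$ are dependent over $\mathbb{E}(y)$. Its entries lie in $\mathbb{E}(u)$, so its rows are dependent over $\mathbb{E}(u)$ as well. This contradicts the independence of the $U_j$. ∎

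The degree $D$ affects only how rich $B$ must be. The length of the sums depends on $r$ alone.

## 4.2 Eliminating the directions

**Theorem 10 (Elimination)** *Let $F\ne0$ be a $(k,d)$-ridge circuit over $\mathbb{E}$ with directions $a_1,\ldots,a_m$, and put $\Lambda:=\Lambda(k,m)$. Suppose that $w\in\mathbb{E}^\kappa$ and $B\subseteq\mathbb{E}^\kappa$ satisfy, for every $j\in[m]$:*

1. *$a_j\cdot w\ne0$;*
2. *$B\cap a_j^\perp$ is $(\Lambda d)$-rich for $a_j$.*

*Then there is $g\in B^{(\Lambda-1)}$ such that the univariate polynomial $F(tw+g)\in\mathbb{E}[t]$ is nonzero.*

**Proof.** We use induction on $m$, for all $k$ and $d$ at once. If $m=0$, then $F$ is a nonzero constant and $g=0$ works.

Let $m\ge1$ and put $u:=a_m\cdot y$. Discard any zero terms of $F$. Write each remaining term as $P_i(u)\,U_i(y)$, where $U_i$ is a ridge term with directions $a_1,\ldots,a_{m-1}$ and degree at most $d$. Renumber the terms so that $U_1,\ldots,U_r$ is a basis, over $\mathbb{E}(u)$, of the span of all the $U_i$. Here $1\le r\le k$. Expressing $F$ in this basis and clearing denominators gives

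$$Q(u)\,F(y)=\sum_{j\in[r]}Q_j(u)\,U_j(y),\tag{1}$$

where $Q\ne0$ and the $Q_j$ are univariate polynomials over $\mathbb{E}$. Since $F\ne0$, some $Q_j$ is nonzero.

By Lemma 9, there are $g_1,\ldots,g_r\in(B\cap a_m^\perp)^{(r-1)}$ such that

$$\Delta(y):=\det\big(U_j(y+g_i)\big)_{i,j\in[r]}\ne0.$$

Expand this determinant. It has $r!\le k!$ terms, and each is, up to sign, a product of $r$ shifts of the $U_j$. So $\Delta$ is a $(k!,kd)$-ridge circuit with directions $a_1,\ldots,a_{m-1}$.

Put $\Lambda':=\Lambda(k!,m-1)$. Since $\Lambda'\cdot kd=\Lambda d$, the same $w$ and $B$ satisfy the hypotheses of the theorem for $\Delta$. By induction there is $g'\in B^{(\Lambda'-1)}$ with $\Delta(tw+g')\ne0$.

Substitute $y=tw+g'+g_i$ in (1), for each $i\in[r]$. Because $a_m\cdot g_i=0$, the form $u$ becomes

$$u(t):=(a_m\cdot w)\,t+a_m\cdot g'$$

for every $i$. We obtain the matrix equation

$$Q(u(t))\cdot\Big(F(tw+g'+g_i)\Big)_{i}=\Big(U_j(tw+g'+g_i)\Big)_{i,j}\cdot\Big(Q_j(u(t))\Big)_{j}.\tag{2}$$

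The matrix on the right has determinant $\Delta(tw+g')\ne0$. The vector on the right is nonzero, because some $Q_j$ is nonzero and $u(t)$ is nonconstant. So the left side of (2) is nonzero, and $F(tw+g'+g_i)\ne0$ for some $i$.

Finally, $g:=g'+g_i$ is a sum of at most $(\Lambda'-1)+(k-1)\le k\Lambda'-1=\Lambda-1$ elements of $B$. ∎

The shifts $g_i$ and the polynomials $Q_j$ depend on $F$, but they occur only in the proof. The set of lines $\{tw+g: g\in B^{(\Lambda-1)}\}$ does not depend on $F$.

## 4.3 Variable reduction

Given $(k,d,n,q)$, we make the following choices.

- Put $\kappa:=k-1$ and $m:=(q^\kappa-1)/(q-1)$. Let $a_1,\ldots,a_m\in\mathbb{F}_q^\kappa$ represent the one-dimensional subspaces of $\mathbb{F}_q^\kappa$.
- Put $\Lambda:=\Lambda(k,m)$, and let $e$ be the least integer with $q^e>\Lambda d$.
- Let $\mathbb{K}=\mathbb{F}_q(\theta)$ have degree $\max(n,k,e)$ over $\mathbb{F}_q$.
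- Put $b:=(1,\theta,\ldots,\theta^{n-1})\in\mathbb{K}^n$ and $w:=(1,\theta,\ldots,\theta^{\kappa-1})\in\mathbb{K}^\kappa$.
- Put $B:=\{\theta^jh:\ 0\le j<e,\ h\in\mathbb{F}_q^\kappa\}$.
- Let $\mathcal{W}$ be the family of Lemma 8 for $n$ and $\kappa$.

The coordinates of $b$ are linearly independent over $\mathbb{F}_q$, and so are those of $w$. For $W\in\mathcal{W}$ and $g\in B^{(\Lambda-1)}$ define the substitution

$$\Psi_{W,g}:\quad x\;\mapsto\;z\,b+W(t\,w+g).\tag{3}$$

We analyze it in two stages.

**Lemma 11** *Let $C\ne0$ be a $\Sigma\Pi\Sigma(k,d,n)$ circuit with $\mathbb{F}_q$-slopes. There is $W\in\mathcal{W}$ such that $C(zb+Wy)$ is a nonzero polynomial in $z,y_1,\ldots,y_\kappa$.*

**Proof.** Discard any zero terms, and homogenize with a new variable $x_0$ to get $\widehat C:=x_0^d\,C(x/x_0)$. This is a nonzero sum of at most $k$ multiplication terms of degree $d$. Each linear factor has the form $cx_0+v\cdot x$ with $c\in\mathbb{F}$ and $v\in\mathbb{F}_q^n$. Call $v$ its slope.

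Apply Theorem 5 to $\widehat C$, and put $N:=\mathrm{radsp}(I)$. The space $N$ is spanned by at most $\kappa$ of these factors. Let $V\subseteq\mathbb{F}_q^n$ be the span of their slopes. By Lemma 8, choose $W\in\mathcal{W}$ such that $W^{\mathsf T}$ is injective on $V$. Let $\Psi$ fix $x_0$ and send $x$ to $zb+Wy$. On linear forms it acts by

$$\Psi(cx_0+v\cdot x)=cx_0+(v\cdot b)\,z+(W^{\mathsf T}v)\cdot y.$$

Fix a linear factor $\ell$ of a term of $\widehat C$. Let $V'\subseteq\mathbb{F}_q^n$ be spanned by $V$ and the slope of $\ell$, and let $V'_{\mathbb{F}}$ be its span over $\mathbb{F}$. The kernel of $W^{\mathsf T}$ on $V'$ has dimension at most one. Since $W$ has its entries in $\mathbb{F}_q$, the kernel on $V'_{\mathbb{F}}$ is either zero or is spanned by a single nonzero vector $v_0\in\mathbb{F}_q^n$. In the second case $v_0\cdot b\ne0$, by the choice of $b$. In both cases the map $v\mapsto(v\cdot b,\,W^{\mathsf T}v)$ is injective on $V'_{\mathbb{F}}$.

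It follows that $\Psi$ is injective on the forms $cx_0+v\cdot x$ with $c\in\mathbb{F}$ and $v\in V'_{\mathbb{F}}$. These include all of $N+\mathbb{F}\ell$. By Lemma 7, $\Psi(\widehat C)\ne0$. This polynomial is homogeneous, so it remains nonzero when $x_0=1$. ∎

**Lemma 12** *Let $C\ne0$ be a $\Sigma\Pi\Sigma(k,d,n)$ circuit with $\mathbb{F}_q$-slopes. Then $\Psi_{W,g}(C)\ne0$ for some $W\in\mathcal{W}$ and $g\in B^{(\Lambda-1)}$.*

**Proof.** Take $W$ from Lemma 11. Regard $F(y):=C(zb+Wy)$ as a nonzero polynomial over the field $\mathbb{E}:=\mathbb{F}(z)$. A linear polynomial $c+v\cdot x$ of $C$ becomes

$$\big(c+(v\cdot b)z\big)+(W^{\mathsf T}v)\cdot y.$$

The first summand lies in $\mathbb{E}$. The vector $W^{\mathsf T}v$ lies in $\mathbb{F}_q^\kappa$, so it is a multiple of some $a_j$. Hence $F$ is a $(k,d)$-ridge circuit over $\mathbb{E}$ with directions $a_1,\ldots,a_m$.

We check the two conditions of Theorem 10. First, $a_j\cdot w\ne0$, because $a_j$ is a nonzero vector over $\mathbb{F}_q$.

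Second, let $E$ be the $\mathbb{F}_q$-span of $1,\theta,\ldots,\theta^{e-1}$, so that $|E|=q^e>\Lambda d$. Choose a basis $h_1,\ldots,h_{\kappa-1}$ of $a_j^\perp$ consisting of vectors in $\mathbb{F}_q^\kappa$. If $\epsilon_i=\sum_{s<e}\epsilon_{is}\theta^s$ with $\epsilon_{is}\in\mathbb{F}_q$, then

$$\sum_i\epsilon_ih_i=\sum_{s<e}\theta^s\Big(\sum_i\epsilon_{is}h_i\Big).$$

Each summand on the right lies in $B\cap a_j^\perp$. So this set is $(\Lambda d)$-rich for $a_j$.

Theorem 10 now gives $g\in B^{(\Lambda-1)}$ with $F(tw+g)\ne0$. By (3), $F(tw+g)=\Psi_{W,g}(C)$. ∎

**Proof of Theorem 2.** The algorithm outputs $\mathbb{K}$ and the substitutions $\Psi_{W,g}$. If $C=0$, all the images are zero. The converse is Lemma 12.

Since $0\in B$ and $|B|\le eq^\kappa$, we have $|B^{(\Lambda-1)}|\le(eq^\kappa)^{\Lambda}$. Also,

$$e\le1+\log_2(\Lambda d)\le(1+\log_2\Lambda)\cdot\log_22d.$$

So the number of substitutions is at most $f_0\cdot n^2(\log_22d)^\Lambda$, where

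$$f_0:=k^2q^{2k^2}\big(q^k(1+\log_2\Lambda)\big)^\Lambda.$$

For every $\varepsilon>0$ and $X\ge1$ we have $\ln X\le(\Lambda/\varepsilon)X^{\varepsilon/\Lambda}$. Hence

$$(\log_22d)^\Lambda\le(2\Lambda/\varepsilon)^\Lambda\,(2d)^\varepsilon.\tag{4}$$

An extension of $\mathbb{F}_q$ of any given degree can be constructed deterministically in time polynomial in that degree and $q$ [Sho90]. Each substitution is computed with $\mathrm{poly}(n,k,\Lambda)$ operations in $\mathbb{K}$. Together with Lemma 8 and (4), this gives a running time of $f(k,q)\cdot\mathrm{poly}(nd)$. ∎

## 4.4 The final hitting set

Let $S\subseteq\mathbb{K}$ be any set of $d+1$ elements. One exists because $|\mathbb{K}|\ge q^e>d$. Define

$$\mathcal{H}:=\big\{\zeta\,b+W(\tau\,w+g)\ :\ W\in\mathcal{W},\ g\in B^{(\Lambda-1)},\ \zeta,\tau\in S\big\}.$$

**Proof of Theorems 3 and 1.** Let $C\ne0$ be a $\Sigma\Pi\Sigma(k,d,n)$ circuit with $\mathbb{F}_q$-slopes. By Lemma 12, some $\Psi_{W,g}(C)$ is a nonzero polynomial in $z,t$. Its degree is at most $d$, so it is nonzero at some $(\zeta,\tau)\in S^2$. Thus $C$ is nonzero at the corresponding point of $\mathcal{H}$.

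By Theorem 2,

$$|\mathcal{H}|\le f_0\cdot n^2(d+1)^2(\log_22d)^\Lambda.$$

By (4), this is at most $n^2d^{2+\varepsilon}$ times a computable function of $k$, $q$ and $\varepsilon$. Taking $\varepsilon=1$ gives the size bound in Theorem 3, and the construction time follows from Theorem 2. The algorithm of Theorem 1 evaluates $C$ on $\mathcal{H}$ and reports zero iff all the values are zero. ∎

# 5 Conclusion

Over a fixed finite field, a depth-3 circuit of any constant top fanin can be tested on a few explicit planes. Their number is polynomial in $n$ and polylogarithmic in $d$. Consequently the exponent of the running time does not depend on the top fanin.

The first open question is the true size of $f$. The tower comes entirely from the step $k\mapsto k!$ in Theorem 10, and we know no example that requires it. Can the length of the sums in that theorem be bounded by a polynomial in $k$ and $m$?

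The second question concerns large fields. There the restricted circuit can have up to $kd$ directions, and eliminating them one at a time is too expensive. Is there a test running in time $f(k)\cdot\mathrm{poly}(nd)$ over $\mathbb{Q}$, or even one running in time $f(k)\cdot\mathrm{poly}(n)\,d^{o(k)}$?

# A The Certificate

**Proof of Theorem 5.** We follow [SS13] and prove a relative statement by induction on $k$. Let $J$ be generated by multiplication terms, and let $C=T_1+\cdots+T_k\notin J$, where every $T_i$ is a multiplication term of degree $d$. We claim that one can add at most $k-1$ generators to $J$ so that the resulting ideal $I$ satisfies $C\equiv\alpha T_i\not\equiv0\pmod I$ for some $i$ and some $\alpha\ne0$. Each new generator will be a product of linear factors of the terms of $C$, and will raise the dimension of the radical span by at most one. The theorem is the case $J=0$.

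First suppose $C\in J+\langle T_1\rangle$. This always holds when $k=1$. The ideal $J$ is homogeneous, and $C$ and $T_1$ have the same degree. So $C\equiv\alpha T_1\pmod J$ for a scalar $\alpha$. Since $C\notin J$, the choice $I=J$ works.

Now suppose $C\notin J+\langle T_1\rangle$. Put $N:=\mathrm{radsp}(J)$, and group the linear factors $\ell$ of $T_1$ according to the space $N+\mathbb{F}\ell$. Let $v_1,\ldots,v_s$ be the products of the groups. If some factors lie in $N$, put their group last. Then, for $i<j$, no factor of $v_i$ lies in $\mathrm{radsp}(J+\langle v_j\rangle)$.

We show that $C\notin J+\langle v_j\rangle$ for some $j$. Assume the contrary, and suppose inductively that $C\equiv G\,v_1\cdots v_{j-1}\pmod J$. Then $G\,v_1\cdots v_{j-1}\in J+\langle v_j\rangle$. Lemma 6 gives $G\in J+\langle v_j\rangle$, so $C\in J+\langle v_1\cdots v_j\rangle$. At $j=s$ this says $C\in J+\langle T_1\rangle$, a contradiction.

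Fix $j$ with $C\notin J':=J+\langle v_j\rangle$. The dimension of $\mathrm{radsp}(J')$ is at most $\dim N+1$. Since $T_1\in J'$, we have $C\equiv T_2+\cdots+T_k\not\equiv0\pmod{J'}$. Apply the induction hypothesis to these $k-1$ terms and the ideal $J'$. ∎

# B The Cancellation Lemma

**Proof of Lemma 6.** Choose linear coordinates in which $\ell$ is the last variable and $\mathrm{radsp}(I)$ lies in the span of the other variables. Let $R$ be the polynomial ring in those other variables. The generators of $I$ lie in $R$, where they generate an ideal $I_0$. The quotient of the full polynomial ring by $I$ is then $(R/I_0)[\ell]$. Multiplication by the variable $\ell$ is injective on this ring. ∎
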